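\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem*{Rels}{Related Works}
\newtheorem*{Out}{Outline of the paper}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Stabgeo}{\Stab^{\mathrm{geo}}}
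\newcommand{\Knum}{K_{\mathrm{num}}}
\newcommand{\CB}{\mathbb{C}}
\newcommand{\RB}{\mathbb{R}}
\newcommand{\QB}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PB}{\mathbb{P}}
\newcommand{\AC}{\mathcal{A}}
\newcommand{\BC}{\mathcal{B}}
\newcommand{\FC}{\mathcal{F}}
\newcommand{\HC}{\mathcal{H}}
\newcommand{\IC}{\mathcal{I}}
\newcommand{\OC}{\mathcal{O}}
\newcommand{\PC}{\mathcal{P}}
\newcommand{\QC}{\mathcal{Q}}
\newcommand{\TC}{\mathcal{T}}
\newcommand{\wt}{\widetilde}

\title[Geometric loci with infinitely many components]{Infinitely many components of geometric loci for all Calabi--Yau threefolds, and disconnectedness of stability manifolds in birational classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Bridgeland stability condition, geometric stability condition, spherical twist, Calabi--Yau threefold, Noether--Lefschetz locus.}
\subjclass[2020]{14F08 (primary), 14J32, 14D07, 14G05 (secondary).}

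\begin{document}

\begin{abstract}
We prove that the geometric stability conditions on any Calabi--Yau threefold $X$ are spread over infinitely many connected components of $\Stab(X)$. The same holds for the product of $X$ with any smooth projective variety. In fact, arbitrarily many of these components contain geometric stability conditions with a common central charge. We also show that every birational class of dimension at least three contains a smooth projective variety whose stability manifold has infinitely many components.

The proof of the first result builds spherical objects from isolated Noether--Lefschetz surfaces and their triple points. Faltings's theorem forces some of them to have large Galois orbits, and two wall-crossings turn them into geometric stability conditions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

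For a smooth complex projective variety $Y$, let $\Stab(Y)$ be the complex manifold of Bridgeland stability conditions on $D^b(Y)$ that have the support property for the lattice $\Knum(Y)$ \cite{Bri}. Its \emph{geometric locus} $\Stabgeo(Y)$ consists of those for which the sheaves $\OC_y$, $y\in Y$, are stable and share one phase. Both spaces are nonempty by \cite{Li,LLL,Che}, and the construction there singles out a connected component $\Stab^\dagger(Y)$.

Nordskova \cite{Nor} found the first varieties with disconnected stability manifold. Ouchi and Yoshida \cite{OY} obtained infinitely many components for several classes of varieties. These include general complete intersection Calabi--Yau threefolds, smooth Dwork quintics, some rational weak Fano varieties, and their products with varieties having finite Albanese morphism. They also discovered that the geometric locus need not stay in one component. For a general quintic, and for its products of the above kind, it meets at least $2^{2875}-1$ components.

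That number comes from the $2875$ lines on the quintic. This leaves two questions. Does the geometric locus meet infinitely many components? Does the phenomenon depend on rigid curves or on generality? We answer both for all Calabi--Yau threefolds.

\subsection{Results}

A \emph{Calabi--Yau threefold} is a smooth complex projective threefold $X$ with $\omega_X\cong\OC_X$ and $H^1(X,\OC_X)=0$.

\begin{thm}[See Section \ref{sub:proof}]\label{thm:A}
Let $Y=X\times W$, where $X$ is any Calabi--Yau threefold and $W$ is any smooth projective variety, possibly a point.
\begin{enumerate}
\item For every $N\geq1$, there are $N$ geometric stability conditions on $Y$ that have the same central charge and lie in pairwise distinct connected components of $\Stab(Y)$. In particular, $\Stabgeo(Y)$ meets infinitely many connected components of $\Stab(Y)$.
\item The central charge of any point of $\Stab^\dagger(Y)$ occurs in infinitely many connected components of $\Stab(Y)$.
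\end{enumerate}
\end{thm}

The main assertion is (1), and (2) is a by-product of its proof. Compared with the theorem on geometric loci in \cite{OY}, the number of components is infinite, the threefold is arbitrary, and there is no condition on the second factor.

The components are told apart by the action of $\Aut(\CB/k)$, where $k$ is a finitely generated field of definition. So we need spherical objects with large orbits. A theorem of Voisin provides a Zariski dense set of surfaces in $X$ carrying spherical sheaves. We make three such sheaves orthogonal and glue them at a common point $x$ of their supports, obtaining a spherical object that determines $x$. With two of the surfaces fixed, $x$ lies on a fixed curve of large gonality. By Faltings's theorem, almost all points of this curve have large orbits.

These spherical objects have rank zero, whereas \cite{OY} produces geometric stability conditions by twisting in vector bundles. We therefore replace the skyscraper sheaves by their second syzygies, find a wall on which all the building blocks are stable, and deform twice.

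Our second result shows that, from dimension three on, no birational invariant can force a stability manifold to be connected.

\begin{thm}[See Section \ref{sec:birational}]\label{thm:B}
Let $V$ be a smooth projective variety with $\dim V\geq3$. There is a birational morphism $Y\to V$, with $Y$ smooth and projective, such that the central charge of any point of $\Stab^\dagger(Y)$ occurs in infinitely many connected components of $\Stab(Y)$.
\end{thm}

\begin{rem}
Theorem \ref{thm:A} fails without the hypothesis $H^1(\OC_X)=0$, because an abelian threefold of Picard rank one has connected stability manifold \cite{FLZ}. Part (1) has no analogue in dimension at most two, where the geometric locus is contractible \cite{Mac,Rek1}. We do not decide whether the $N$ stability conditions in (1) can always be replaced by infinitely many. Nor do we settle Theorem \ref{thm:A} for Calabi--Yau manifolds of higher dimension, or Theorem \ref{thm:B} for surfaces.
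\end{rem}

\begin{Rels}
Separating components by a numerically trivial symmetry is Nordskova's idea \cite{Nor}. We use it in the semilinear form given in \cite{OY}. Section \ref{sec:local} and Proposition \ref{prop:wall}(1) adapt arguments of \cite[Sections 3 and 5.1]{OY}.

The density of isolated Noether--Lefschetz surfaces is due to Voisin \cite{Voi92,Voi06}. The associated sheaves are known in physics as D4-branes rigidified by flux \cite{DM}. Lemma \ref{lem:faltings} is the argument of Frey \cite{Fre} and Abramovich--Harris \cite{AH}. Lemma \ref{lem:kernel} is a case of Rekuski's theorem on kernel sheaves \cite{Rek2}; we include a proof to exhibit the uniformity we need. Section \ref{sec:birational} uses Hironaka's device of blowing up two curves that meet twice.
\end{Rels}

\begin{Out}
Section \ref{sec:prelim} collects what we need on induced stability conditions. Section \ref{sec:criteria} separates components by Galois conjugate spherical twists, with no orthogonality assumption. Section \ref{sec:local} describes stability near a wall. The spherical objects are constructed in Section \ref{sec:NL}. Theorems \ref{thm:A} and \ref{thm:B} are proved in Sections \ref{sec:geometric} and \ref{sec:birational}.
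\end{Out}

\section{Preliminaries on stability conditions}\label{sec:prelim}

We write stability conditions as $\sigma=(Z,\PC)$, and $\phi^\pm_\sigma$ for the extreme Harder--Narasimhan (HN) phases. The abelian category $\PC(1)$ has finite length, and its simple objects are the stable objects of phase one. The map $\sigma\mapsto Z$ is a local homeomorphism for Bridgeland's metric, which controls both $\phi^\pm$ and the logarithm of the mass \cite{Bri}.

For a spherical object $G$ on a Calabi--Yau threefold, the twist $T_G$ is an autoequivalence with
\[
T_G(E)=\Cone(\RHom(G,E)\otimes G\to E),\qquad T_G(G)=G[-2];
\]
see \cite{ST}. Two objects are \emph{orthogonal} if $\RHom$ between them vanishes in both directions. On a Calabi--Yau threefold one direction suffices.

\subsection{Stability conditions from projective embeddings}

Let $j\colon Y\hookrightarrow\PB^n$ be a smooth subvariety and $\tau=(Z,\QC)\in\Stab(\PB^n)$. We denote by $j^\sharp\tau$ the pair formed by $Z\circ j_*$ and the categories $\{E\mid j_*E\in\QC(\phi)\}$. When this pair is a stability condition, $j_*$ preserves HN filtrations.

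\begin{thm}[\cite{Li,LLL,Che,CF}]\label{thm:Li}
There is a continuous family $\tau_{\xi,\theta}\in\Stab(\PB^n)$, for $\xi>0$ and $\theta\in\RB$, with central charges $-\int e^{-(\theta+\sqrt{-1}\xi)H}\ch$ and the following properties.
\begin{enumerate}
\item For each $j$ there is $\xi_0$ such that the $j^\sharp\tau_{\xi,\theta}$ with $\xi>\xi_0$ form a continuous family in $\Stab(Y)$. All $\OC_y$ are stable of phase one for them.
\item With respect to $\tau_{\xi,\theta}$, we have $|\phi^-(E(-1))-\phi^-(E)|\leq n/(\pi\xi)$ for all $E\neq0$.
\item Each $\tau_{\xi,\theta}$ is fixed by $\mathrm{PGL}_{n+1}(\CB)$ and by the semilinear action of $\Aut(\CB)$.
\end{enumerate}
\end{thm}

Part (1) combines \cite[Theorem 6.2]{LLL} with the full support property of \cite{Che}; see \cite[Theorem 1.13]{OY}. By continuity, (2) and (3) need only be checked for rational parameters. There, (2) is \cite[Theorem 2.4 and the proof of Corollary 2.9]{CF}. Projective invariance follows from \cite[Corollary 3.5.2]{Pol}; see \cite[Lemma 5.16]{OY}. Finally, $\tau_{\xi,\theta}$ is induced from a stability condition on the $n$-th power of an elliptic curve, which we take to be defined over $\QB$. That stability condition is determined by its central charge and the phase of points \cite[Theorem 5.1]{Li}, so $\Aut(\CB)$ fixes it.

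By definition, $\Stab^\dagger(Y)$ is the component containing the family in (1). It does not depend on $j$ \cite[Theorem 4.2]{Che}.

\begin{lem}\label{lem:simple}
For $\xi\gg0$, the functor $j_*$ sends $j^\sharp\tau_{\xi,\theta}$-stable objects of phase one to $\tau_{\xi,\theta}$-stable objects.
\end{lem}

\begin{proof}
Let $\PC$ and $\QC$ be the slicings on $Y$ and $\PB^n$. Let $E\in\PC(1)$ be simple, and let $B\subset j_*E$ be a simple subobject in $\QC(1)$. The ideal $\IC_Y$ has a finite resolution by sums of line bundles. So Theorem \ref{thm:Li}(2) gives $B\otimes^L\IC_Y\in\QC(>0)$ once $\xi$ exceeds a bound depending only on $j$. The triangle
\[
B\longrightarrow j_*j^*B\longrightarrow B\otimes^L\IC_Y[1]
\]
then shows that $j^*B\in\PC(\geq1)$. The adjoint map $j^*B\to E$ therefore factors through the phase one HN factor $B_1$ of $j^*B$. The map $B_1\to E$ is nonzero, hence surjective.

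Since $B\otimes^L\IC_Y[1]\in\QC(>1)$, both maps
\[
\Hom(j_*B_1,C)\to\Hom(j_*j^*B,C)\to\Hom(B,C)
\]
are injective for $C\in\QC(1)$. Thus $B\to j_*B_1$ is surjective as well, and $B=j_*E$.
\end{proof}

\subsection{Double tilts}\label{sub:tilt}

Let $j\colon X\hookrightarrow\PB^n$ be a Calabi--Yau threefold with hyperplane class $H$. For $\xi\gg0$, define $\beta$, $\alpha>0$ and $v_i$ by
\[
\beta=\theta+\frac{n+1}2,\qquad
\alpha^2=\frac{\xi^2}3-\frac{H\ch_2(N_{X/\PB^n})}{6H^3},\qquad
v_i(E)=\frac{H^{3-i}\,(e^{-\beta H}\ch E)_i}{H^3}.
\]
By Grothendieck--Riemann--Roch, the central charge of $j^\sharp\tau_{\xi,\theta}$ satisfies
\begin{equation}\label{eq:Im}
\Im Z=\xi H^3\bigl(v_2-\tfrac12\alpha^2v_0\bigr).
\end{equation}

We recall the two tilts of \cite{BMT}. Let $\TC_\beta$ consist of the sheaves with $\mu_H^->\beta$, and $\FC_\beta$ of those with $\mu_H^+\leq\beta$, where $\mu_H=H^2\ch_1/(H^3\rk)$. On the heart $\BC=\langle\FC_\beta[1],\TC_\beta\rangle$ we have $v_1\geq0$. Put
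\[
\nu=(v_2-\tfrac12\alpha^2v_0)/v_1,
\]
with $\nu=+\infty$ if $v_1=0$. Let $\TC'_\alpha$ and $\FC'_\alpha$ consist of the objects of $\BC$ whose HN factors have $\nu>0$ and $\nu\leq0$, respectively. Put $\AC=\langle\FC'_\alpha[1],\TC'_\alpha\rangle$.

An object of $\BC$ with $v_1=\Im Z=0$ is a zero-dimensional sheaf \cite[Lemma 3.2.1 and its proof]{BMT}. A $\nu$-semistable object satisfies
\begin{equation}\label{eq:BG}
v_1^2\geq2v_0v_2
\end{equation}
by \cite[Corollary 7.3.2]{BMT}; see \cite[Theorem 3.5]{BMS} for real parameters.

\begin{prop}\label{prop:heart}
For $\theta\in\QB$ and all real $\xi\gg0$, the heart $\PC((0,1])$ of $j^\sharp\tau_{\xi,\theta}$ is $\AC$. Consequently, for $D\in\PC(1)$, the object $\HC^{-1}_\BC(D)$ is zero or $\nu$-semistable of slope zero, and $\HC^0_\BC(D)$ is a zero-dimensional sheaf.
\end{prop}

\begin{proof}
The second assertion follows from the first and \eqref{eq:Im}. For rational $\xi$, the first is the theorem of Cheng and Feyzbakhsh \cite[Theorem 1.2]{CF}. (They choose $j$ to minimize the lower bound for $\xi$. We use the theorem for an arbitrary $j$, as in \cite[Lemma 5.5]{OY}.)

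Let $\xi$ be irrational. We index slicings and central charges by $\xi$. Below, $\xi'$ runs over all rational numbers sufficiently close to $\xi$, and $\alpha'$ is the corresponding parameter. By \eqref{eq:Im},
\begin{equation}\label{eq:sign}
\text{if $\Im Z_\xi(Q)=0$, then $\Im Z_{\xi'}(Q)$ is not positive for all $\xi'$.}
\end{equation}

We claim that an object $E$ lying in every $\PC_{\xi'}(>0)$ lies in $\PC_\xi(>0)$. Otherwise, by continuity, there is a triangle $E\to Q\to E'[1]$ with $0\neq Q\in\PC_\xi(0)$ and $E'\in\PC_\xi(>0)$. Then $Q\in\PC_{\xi'}((0,1))$ for all $\xi'$, contrary to \eqref{eq:sign}.

We have $\BC\subset\PC_{\xi'}((-1,1])$, so the claim and continuity give $\BC\subset\PC_\xi((-1,1])$. Hence $\PC_\xi((0,1])$ is the tilt of $\BC$ at the torsion pair
\[
\TC=\BC\cap\PC_\xi(>0),\qquad\FC=\BC\cap\PC_\xi(\leq0).
\]
By the claim, objects of $\BC$ with $v_1=0$ lie in $\TC$. So every nonzero object of $\FC$ has $v_1>0$ and $\Im Z_\xi\leq0$. As $\FC$ is closed under subobjects, $\FC\subset\FC'_\alpha$.

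Suppose that an object of $\TC$ has a nonzero quotient $Q\in\FC'_\alpha$. Then $Q\in\TC$, $v_1(Q)>0$ and $\Im Z_\xi(Q)\leq0$, so $Q\in\PC_\xi(1)$. It follows that $Q\in\BC\cap\PC_{\xi'}(>0)=\TC'_{\alpha'}$, and $\Im Z_{\xi'}(Q)>0$ for all $\xi'$. This contradicts \eqref{eq:sign}. Therefore $\TC\subset\TC'_\alpha$, and the two torsion pairs agree.
\end{proof}

\subsection{Products}

Let $Y=X\times W$. For $E\in D^b(X)$ and $w\in W$, put $E^w=E\boxtimes\OC_w$. Its pushforward to $X$ is $E$. The K\"unneth formula gives
\begin{equation}\label{eq:kunneth}
\Ext^i_Y(E^w,F^w)=\bigoplus_{l\geq0}\Ext_X^{i-l}(E,F)\otimes\textstyle\bigwedge^lT_wW.
\end{equation}
An autoequivalence $\Phi$ of $D^b(X)$ extends to the autoequivalence $\wt\Phi=\Phi\boxtimes\mathrm{id}$ of $D^b(Y)$, and $\wt\Phi(E^w)=\Phi(E)^w$.

\section{Criteria for disconnectedness}\label{sec:criteria}

Call a finitely generated subfield $k\subset\CB$ \emph{large} for $Y$ if $Y$, a projective embedding $j$, and a set of objects generating $\Knum(Y)$ are all defined over $k$. If $Y=X\times W$, we also require that the two factors, their chosen embeddings, and a point $w_0\in W$ be defined over $k$. Large fields exist, and a finitely generated extension of a large field is large.

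The group $\Gamma_k=\Aut(\CB/k)$ acts on $D^b(Y)$ by semilinear exact autoequivalences $E\mapsto gE$. It permutes the skyscraper sheaves, and it acts trivially on $\Knum(Y)$ if $k$ is large. Thus it acts on $\Stab(Y)$ by the isometries $(Z,\PC)\mapsto(Z,g\PC)$. These preserve central charges and the geometric locus.

\begin{lem}[cf.\ {\cite{Nor}, \cite[Lemma 2.1]{OY}}]\label{lem:fixed}
If $k$ is large, then $\Gamma_k$ fixes every point of $\Stab^\dagger(Y)$.
\end{lem}

\begin{proof}
The fixed locus of $g\in\Gamma_k$ is closed. It is open because $g$ preserves central charges and $\sigma\mapsto Z$ is locally injective. It contains $j^\sharp\tau_{\xi,\theta}$ by Theorem \ref{thm:Li}(3).
\end{proof}

We will have no control over the Ext groups between Galois conjugates. The next criterion uses stability in place of orthogonality.

\begin{prop}\label{prop:separate}
Let $Y=X\times W$ with $X$ a Calabi--Yau threefold, let $k$ be large, and put $\Sigma=\Stab^\dagger(Y)$. Let $G\in D^b(X)$ be a spherical object such that $G^{w_0}$ is stable for some $\sigma\in\Sigma$. If $G_1,G_2$ are nonisomorphic $\Gamma_k$-conjugates of $G$, then
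\[
\wt T_{G_1}^{-1}\Sigma\neq\wt T_{G_2}^{-1}\Sigma.
\]
\end{prop}

\begin{proof}
In this proof, the phases of $E\in D^b(X)$ are the HN phases of $E^{w_0}$ for $\sigma$. By Lemma \ref{lem:fixed}, $G_1^{w_0}$ and $G_2^{w_0}$ are nonisomorphic stable objects of the same phase $\phi$. By \eqref{eq:kunneth} and Serre duality on $X$, the complex $\RHom(G_1,G_2)$ is concentrated in degrees $1$ and $2$.

Write $T_i=T_{G_i}$ and $\Phi=T_1T_2^{-1}$. The object $T_1G_2$ is an extension of $G_2$ and copies of $G_1$ and $G_1[-1]$, so its phases are at least $\phi-1$. Hence the phases of $\Phi G_2=T_1G_2[2]$ are at least $\phi+1$.

Suppose that the two components coincide. Then $\wt\Phi^{-1}\sigma$ lies in $\Sigma$, so it is fixed by $\Gamma_k$. It follows that $\Phi G_1$ and $\Phi G_2$ have the same phases. Applying $T_1$ to the triangle $T_2^{-1}G_1\to G_1\to\RHom(G_1,G_2)^*\otimes G_2$ gives a triangle
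\[
\Phi G_1\longrightarrow G_1[-2]\longrightarrow T_1G_2[1]^{\oplus a}\oplus T_1G_2[2]^{\oplus b}.
\]
The outer terms have phases at least $\phi$, whereas the middle term has phase $\phi-2$. This is a contradiction.
\end{proof}

\section{A local criterion for stability}\label{sec:local}

Fix $\sigma=(Z,\PC)\in\Stab(Y)$ and a homomorphism $\vartheta\colon\Knum(Y)\to\RB$. For small $\epsilon>0$, let $\sigma_\epsilon$ be the deformation of $\sigma$ with central charge $Z_\epsilon=Z-\sqrt{-1}\epsilon\vartheta$. Following King \cite{Kin}, we call $0\neq E\in\PC(1)$ \emph{$\vartheta$-stable} if $\vartheta(E)=0$ and $\vartheta(B)<0$ for all subobjects $0\neq B\subsetneq E$ in $\PC(1)$.

\begin{lem}\label{lem:king}
Fix $M>0$. For all sufficiently small $\epsilon>0$, every $\vartheta$-stable object $E\in\PC(1)$ with $|Z(E)|\leq M$ is $\sigma_\epsilon$-stable of phase one.
\end{lem}

\begin{proof}
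The first step is \cite[Lemma 3.1]{OY}. Suppose that $\sigma_\epsilon$ has distance less than $\delta<1/4$ from $\sigma$. Filter $E$ by $\sigma_\epsilon$-stable factors $B_1,\dots,B_s$ of nonincreasing phase. Their phases lie in $(1-\delta,1+\delta)$. A $\sigma$-HN factor of any $B_i$ has phase within $2\delta$ of $1$ and mass at most $e^{2\delta}M\leq2M$. By the support property, $\sigma$-semistable objects of mass at most $2M$ have finitely many classes. So for small $\delta$, independent of $E$, all these factors have phase exactly $1$. Thus every $B_i$ lies in $\PC(1)$, and the filtration is a filtration in $\PC(1)$.

If $s\geq2$, then $\vartheta(B_1)<0$, so $B_1$ has $\sigma_\epsilon$-phase less than $1$. The same then holds for all $B_i$, whence $\Im Z_\epsilon(E)>0$. This contradicts $\vartheta(E)=0$. So $s=1$, and the phase is one because $Z_\epsilon(E)$ is real.
\end{proof}

\begin{lem}\label{lem:extension}
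Let $Y=X\times W$ with $X$ a Calabi--Yau threefold. Let $G,P\in D^b(X)$, where $G$ is spherical and $\RHom(G,P)=\CB^r[-1]$. Assume that $G^w$ and $P^w$ are $\sigma$-stable of phase one, that $\vartheta(G^w)>0$, and that $\vartheta((T_GP)^w)=0$. Then $(T_GP)^w$ lies in $\PC(1)$ and is $\vartheta$-stable.
\end{lem}

\begin{proof}
The twist triangle gives an exact sequence $0\to P^w\to(T_GP)^w\to(G^w)^{\oplus r}\to0$ in $\PC(1)$. We have
\[
\RHom(G,T_GP)=\RHom(G[2],P)=\CB^r[-3].
\]
By \eqref{eq:kunneth}, $(T_GP)^w$ contains no copy of $G^w$. Hence every nonzero proper subobject $B$ contains $P^w$, and the quotient by $B$ is $(G^w)^{\oplus s}$ with $s\geq1$. Thus $\vartheta(B)=-s\vartheta(G^w)<0$.
\end{proof}

\section{Spherical objects from Noether--Lefschetz loci}\label{sec:NL}

Let $X$ be a Calabi--Yau threefold with a very ample line bundle $\OC_X(1)$ of class $H$, and put $L=\OC_X(d)$. A smooth surface $i\colon D\hookrightarrow X$ in $|L|$ has $\omega_D=L|_D$ and $H^1(\OC_D)=0$. For $\lambda\in H^{1,1}(D)$, contraction with the Kodaira--Spencer class gives a map
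\[
\mu_\lambda\colon H^0(D,L|_D)\longrightarrow H^2(D,\OC_D)
\]
between spaces of the same positive dimension. If $\lambda$ is the class of a line bundle, $\mu_\lambda(v)$ is the obstruction to extending the bundle along the first order deformation $v$ of $D$.

\begin{thm}[Voisin {\cite[Proposition 2]{Voi06}}]\label{thm:voisin}
For $d\gg0$ and general $D\in|L|$, there is $\lambda\in H^{1,1}(D)$ such that $\mu_\lambda$ is surjective, hence bijective.
\end{thm}

From now on $d$ is large enough for this theorem.

\subsection{Orthogonal spherical sheaves}

\begin{dfn}
An \emph{NL pair} $(D,\lambda)$ consists of a smooth $D\in|L|$ and a line bundle $\lambda$ on $D$ such that $\mu_\lambda$ is bijective and $i_*c_1(\lambda)=0$ in $H^4(X,\QB)$. We call $i_*\lambda$ an \emph{NL sheaf}, and we put $n(\lambda)=-c_1(\lambda)^2/2$.
\end{dfn}

For an NL pair, $c_1(\lambda)$ is nonzero and orthogonal to $H$, so $n(\lambda)>0$ by the Hodge index theorem. For $b\neq0$, $(D,\lambda^b)$ is again an NL pair, and $n(\lambda^b)=b^2n(\lambda)$. Grothendieck--Riemann--Roch gives
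\begin{equation}\label{eq:class}
[i_*\lambda]=[\OC_D]-n(\lambda)[\OC_x]\quad\text{in }\Knum(X).
\end{equation}

\begin{lem}\label{lem:NL}
The surfaces occurring in NL pairs are Zariski dense in $|L|$, and every NL sheaf is spherical.
\end{lem}

\begin{proof}
Take $(D,\lambda)$ as in Theorem \ref{thm:voisin}. Bijectivity is a Zariski open condition on $\lambda$, so we may take $\lambda$ real. Parallel transport maps the total space of the bundle of real $(1,1)$-classes on nearby surfaces to $H^2(D,\RB)$. By Green's criterion this map is a submersion at $(D,\lambda)$; see \cite[proof of Proposition 1]{Voi06}. Hence there are pairs $(D',\lambda')$ arbitrarily close to $(D,\lambda)$ with $\lambda'$ rational of type $(1,1)$ and $\mu_{\lambda'}$ bijective.

Now $H^2(D',\QB)=H^2(X,\QB)\oplus\Ker i_*$. Classes in the first summand have type $(1,1)$ on every surface, so they have $\mu=0$. Projecting $\lambda'$ to the second summand and clearing denominators gives an NL pair on $D'$. This proves density.

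Let $S=i_*\lambda$ be an NL sheaf. Clearly $\Hom(S,S)=\CB$. A first order deformation of $S$ is locally cyclic, so it is a line bundle on a first order deformation $v$ of $D$ in $X$. Then $\mu_\lambda(v)=0$, so $v=0$. As $H^1(\OC_D)=0$, the deformation is trivial. Thus $\Ext^1(S,S)=0$, and $S$ is spherical by Serre duality.
\end{proof}

Call an NL pair $(D,\lambda)$ \emph{good} if $H^*(D\cap D',L\otimes\lambda)=0$ for general $D'\in|L|$. Recall that $B\subset\ZZ$ is \emph{syndetic} if finitely many of its translates cover $\ZZ$.

\begin{lem}\label{lem:good}
Let $(D,\lambda)$ be an NL pair and let $B\subset\ZZ$ be syndetic. Then $(D,\lambda^b)$ is good for infinitely many $b\in B$.
\end{lem}

\begin{proof}
Take a Lefschetz pencil on $D$ cut out by members of $|L|$. Let $C$ be its generic fiber, a curve of genus $L^3+1$ over $K=\CB(t)$, and let $J$ be its Jacobian. Since $H^1(D,\QB)=0$, the first cohomology of a smooth fiber is its vanishing cohomology. It is spanned by the vanishing cycles, these are conjugate up to sign, and the monodromy acts irreducibly \cite[Chapter 3]{VoiII}. Consequently $J$ is simple over $K$. Moreover no vanishing cycle is homologous to zero, so all fibers are integral.

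The bundle $\lambda|_C$ has degree zero, and we claim that it has infinite order in $J(K)$. If $\lambda^b|_C$ is trivial, then the pullback of $\lambda^b$ to the total space of the pencil is a multiple of a fiber. Hence $b^2n(\lambda)=0$ and $b=0$.

By simplicity, the powers of $\lambda|_C$ are Zariski dense in $J$. Since $B$ is syndetic and $J$ is irreducible, the powers with exponent in $B$ are dense too. The degree of $L|_C$ is the genus minus one, so $\{\eta\in J\mid H^*(C,L\otimes\eta)\neq0\}$ is a theta divisor. Infinitely many $\lambda^b|_C$ with $b\in B$ lie outside it, and semicontinuity finishes the proof.
\end{proof}

\begin{prop}\label{prop:orthogonal}
Let $(D_1,\lambda_1),\dots,(D_s,\lambda_s)$ be good NL pairs, where $s\geq0$, and let $U\subset|L|$ be a nonempty Zariski open set. There is a good NL pair $(D,\lambda)$, with $D\in U$ and $n(\lambda)$ as large as we like, whose NL sheaf is orthogonal to the NL sheaves $S_1,\dots,S_s$ of the given pairs.
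\end{prop}

\begin{proof}
By Lemma \ref{lem:NL}, there is an NL pair $(D,\lambda)$ with $D\in U$ such that each $C_l=D\cap D_l$ is a smooth curve and $H^*(C_l,L\otimes\lambda_l)=0$. Grothendieck duality for $i\colon D\hookrightarrow X$ gives
\[
\RHom(i_*\lambda^b,S_l)=\mathbf R\Gamma(C_l,L\otimes\lambda_l\otimes\lambda^{-b})[-1].
\]
By semicontinuity, these complexes all vanish when $(\lambda^b|_{C_l})_l$ lies in a certain analytic neighborhood of the identity in the compact group $\prod_l\Pic^0(C_l)$. The set of such $b$ is syndetic by compactness. By Lemma \ref{lem:good}, it contains $b$ of arbitrarily large absolute value for which $(D,\lambda^b)$ is good.
\end{proof}

\subsection{Triple points with large Galois orbits}

We use two arithmetic theorems. First, the rational points of an abelian variety over a finitely generated field form a finitely generated group \cite{LN}. Second, if a subvariety of a complex abelian variety contains no translate of a nonzero abelian subvariety, then it meets every finitely generated subgroup in a finite set \cite{Fal}.

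\begin{lem}\label{lem:faltings}
Let $C$ be a smooth curve cut out by two members of $|L|$ and defined over a finitely generated field $k$. Only finitely many points of $C(\CB)$ have a $\Gamma_k$-orbit of cardinality at most $d$.
\end{lem}

\begin{proof}
We have $\omega_C=\OC_C(2d)$ with $\OC_C(1)$ very ample. So an effective divisor of degree at most $2d$ imposes independent conditions on $H^0(\omega_C)$, and it has $h^0=1$.

Fix $e\leq d$. Effective divisors of degree $e$ inject into $\Pic^e(C)$; let $W_e$ be the image. Suppose that $\Delta+A\subset W_e$ for an effective divisor $\Delta$ and an abelian subvariety $A$. For $a\in A$, the effective divisors in the classes $\Delta+a$ and $\Delta-a$ add up to the unique member of $|2\Delta|$. This leaves finitely many possibilities for $a$, so $A=0$.

An orbit of cardinality $e$ is an effective divisor defined over $k$. The classes of such divisors lie in $W_e$ and in one coset of the finitely generated group $\Pic^0(C)(k)$. Hence there are finitely many.
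\end{proof}

\begin{setup}\label{setup}
Let $Y=X\times W$ and $N\geq1$, and assume that $d\geq N^2$. Applying Proposition \ref{prop:orthogonal} twice, choose good NL pairs $(D_1,\lambda_1)$ and $(D_2,\lambda_2)$ with orthogonal NL sheaves $S_1,S_2$, such that $C=D_1\cap D_2$ is a smooth curve. Let $k$ be a large field for $Y$ over which both pairs are defined.

Apply Proposition \ref{prop:orthogonal} once more to obtain $(D_3,\lambda_3)$ with the following properties, where $n_l=n(\lambda_l)$:
\begin{enumerate}
\item its NL sheaf $S_3$ is orthogonal to $S_1$ and $S_2$;
\item $D_3$ is transverse to $C$ and avoids the finite set of Lemma \ref{lem:faltings};
\item $n_3>3\max(n_1,n_2)$ and $n_3>1$.
\end{enumerate}
Fix $x\in C\cap D_3$. Its $\Gamma_k$-orbit has more than $N^2$ elements. Put $A_l=S_l[1]$.

Write $(-)^\vee$ for the derived dual. The objects $Q_l=S_l^\vee[1]$ are line bundles on the surfaces $D_l$, and they are mutually orthogonal spherical sheaves. Choose surjections $Q_l\to\OC_x$, and put
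\[
Q=Q_1\oplus Q_2\oplus Q_3,\qquad F=\Ker(Q\to\OC_x),\qquad G=F^\vee[2].
\]
\end{setup}

Dualizing the sequence that defines $F$, we obtain a triangle
\begin{equation}\label{eq:G}
A_1\oplus A_2\oplus A_3\longrightarrow G\longrightarrow\OC_x,
\end{equation}
in which each component $\OC_x\to A_l[1]$ of the connecting map is nonzero. In particular $\HC^0(G)=\OC_x$, so $G$ determines $x$.

\begin{lem}\label{lem:G}
The object $G$ is spherical.
\end{lem}

\begin{proof}
It suffices to treat $F$. The map $u\colon\Ext^1(\OC_x,\OC_x)\to\Ext^1(Q,\OC_x)$ is the projection from $T_xX$ to the sum of the normal lines of $D_1,D_2,D_3$. It is bijective by transversality. Since $\Ext^2(Q,\OC_x)=0$, applying $\Hom(-,\OC_x)$ to $0\to F\to Q\to\OC_x\to0$ gives
\[
\Hom(F,\OC_x)=\Hom(Q,\OC_x)/\CB=\CB^3/\CB,\qquad\Ext^1(F,\OC_x)=\Ext^2(\OC_x,\OC_x).
\]
We have $\Ext^i(\OC_x,Q)=0$ for $i\leq1$, and $\Ext^i(Q,Q)=0$ for $i=1,2$. So applying $\Hom(-,Q)$ gives
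\[
\Hom(F,Q)=\Hom(Q,Q)=\CB^3,\qquad\Ext^1(F,Q)=\Ext^2(\OC_x,Q).
\]
The long exact sequence for $\Hom(F,-)$ therefore begins
\[
0\to\Hom(F,F)\to\CB^3\twoheadrightarrow\CB^3/\CB\to\Ext^1(F,F)\to\Ext^2(\OC_x,Q)\to\Ext^2(\OC_x,\OC_x).
\]
The last map is Serre dual to $u$. Hence $\Hom(F,F)=\CB$ and $\Ext^1(F,F)=0$.
\end{proof}

\section{Geometric loci of Calabi--Yau threefolds and their products}\label{sec:geometric}

We keep Setup \ref{setup} and put $\Sigma=\Stab^\dagger(Y)$.

\subsection{Second syzygies of points}

For $a\geq1$ and $y\in X$, the sheaf $\IC_y(a)$ is globally generated and has no higher cohomology. Define $M_y$ by
\begin{equation}\label{eq:M}
0\longrightarrow M_y\longrightarrow H^0(\IC_y(a))\otimes\OC_X\longrightarrow\IC_y(a)\longrightarrow0.
\end{equation}
Let $R$ be its rank.

\begin{lem}[cf.\ \cite{Rek2}]\label{lem:kernel}
For $a\gg0$, the sheaf $M_y$ is $\mu_H$-stable for every $y\in X$.
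\end{lem}

\begin{proof}
Put $h=H^3$, and measure degrees against $H^2$. We first bound the sections of a line bundle $\Lambda$ of degree $e\geq1$. Restricting twice to hyperplane sections, down to a smooth curve $C_0$ of genus $h+1$, gives
\[
h^0(X,\Lambda)\leq\sum_{u\geq1}u\,h^0\bigl(C_0,\Lambda(1-u)\bigr).
\]
We have $h^0(C_0,\Lambda(1-u))=\max(e-uh,0)$, except when $0\leq e-(u-1)h\leq2h$. This happens for at most three values of $u$, and then the error is at most $h+1$. Summing, we find a constant $c$, independent of $\Lambda$, with
\begin{equation}\label{eq:h0}
h^0(X,\Lambda)\leq\frac{e^3}{6h^2}+ce.
\end{equation}

The sheaf $M_y$ has degree $-ah$ and rank $R=a^3h/6+O(a)$. Let $B\subset M_y$ be a saturated subsheaf of degree $-e$ and rank $s$, where $0<s<R$. We must prove that $e/s>ah/R$, and we may assume that $e\leq ah-1$.

The quotient $E=\OC_X^{\oplus(R+1)}/B$ is torsion-free and globally generated, of degree $e$ and rank $R+1-s$. As $H^0(B)\subset H^0(M_y)=0$, we have $h^0(E)\geq R+1$. Outside a subset of codimension two, $R-s$ general sections of $E$ span a trivial subbundle with quotient $\det E$. Hence $h^0(E)\leq R-s+h^0(\det E)$, that is, $h^0(\det E)\geq s+1$. In particular $e\geq1$, and \eqref{eq:h0} gives
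\[
\frac se\leq\frac{(ah-1)^2}{6h^2}+c=\frac{a^2}6-\frac a{3h}+O(1).
\]
For large $a$, independent of $y$ and $B$, this is less than $R/(ah)=a^2/6+O(1)$.
\end{proof}

Fix such an $a$. For $m\in\ZZ$, put $P_y=M_y(m)[1]$. Since $T_{\OC_X}(\OC_y)=\IC_y[1]$ and $T_{\OC_X}(\IC_y(a))=M_y[1]$, we have
\[
P_y=\Psi(\OC_y),\qquad\Psi=[-1]\circ(-\otimes\OC_X(m))\circ T_{\OC_X}\circ(-\otimes\OC_X(a))\circ T_{\OC_X}.
\]
The autoequivalence $\Psi$ is defined over $k$, so it commutes with $\Gamma_k$.

\begin{lem}\label{lem:degree}
For $m\gg0$ and all $y\in X$, the complexes $\RHom(A_3,P_y)$ and $\RHom(G,P_y)$ are concentrated in degree one.
\end{lem}

\begin{proof}
The objects $A_3$ and $G$ have the form $E^\vee[2]$, with $E=Q_3$ and $E=F$ respectively. We have
\[
\RHom(E^\vee[2],P_y)=\mathbf R\Gamma(X,E\otimes^LM_y(m))[-1].
\]
By \eqref{eq:M}, $\mathcal Tor_i(E,M_y)\cong\mathcal Tor_{i+2}(E,\OC_y)$ for $i\geq1$. This vanishes because $E$ has no zero-dimensional subsheaf. The sheaves $E\otimes M_y$, $y\in X$, form a bounded family, so Serre vanishing holds uniformly in $y$.
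\end{proof}

\subsection{A common wall}

Embed $X$ by $\OC_X(1)$, embed $W$ in a projective space, and let $j\colon Y\hookrightarrow\PB^n$ be the resulting Segre embedding. Its restrictions $j_w\colon X=X\times\{w\}\hookrightarrow\PB^n$ have hyperplane class $H$ and are projectively equivalent. By Theorem \ref{thm:Li}(3), $j_w^\sharp\tau_{\xi,\theta}$ does not depend on $w$. We apply Section \ref{sub:tilt} to $j_w$.

Choose $\theta\in\QB$ so that $\beta=-d/2$. Then $v_0(S_l)=v_2(S_l)=0$ and $v_1(S_l)=d$ by \eqref{eq:class}. Next put $t=v_1(M_y(m))/R$. For $m\gg0$, choose $\xi$ so that $\alpha^2=2v_2(M_y(m))/R$. The difference $t^2-\alpha^2$ is independent of $m$ and $y$. Therefore
\begin{equation}\label{eq:limit}
\xi\to\infty,\qquad\alpha\to\infty,\qquad t-\alpha\to0\qquad\text{as }m\to\infty.
\end{equation}
Let $\PC$ be the slicing of $j_w^\sharp\tau_{\xi,\theta}$ on $X$, and put $\sigma_0=(Z_0,\PC_0)=j^\sharp\tau_{\xi,\theta}\in\Sigma$.

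\begin{prop}\label{prop:wall}
For $m\gg0$ the following hold.
\begin{enumerate}
\item The objects $A_1,A_2,A_3$, and $\OC_y$ and $P_y$ for all $y\in X$, are simple objects of $\PC(1)$.
\item For $E\in\PC(1)$ and $w\in W$, we have $E^w\in\PC_0(1)$. The subobjects of $E^w$ in $\PC_0(1)$ are exactly the $B^w$ with $B\subset E$ in $\PC(1)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Skyscraper sheaves are covered by Theorem \ref{thm:Li}. Let $E$ be $S_l$ or $M_y(m)$. Then $E\in\TC_\beta$ and $\nu(E)=0$. We first show:
\begin{itemize}
\item[$(*)$] every nonzero $\nu$-semistable subobject $B\subset E$ in $\BC$ with $\nu(B)\geq0$ is a subsheaf with zero-dimensional quotient.
\end{itemize}
The object $B$ is a sheaf, and there is an exact sequence of sheaves $0\to K\to B\to I\to0$ with $K\in\FC_\beta$ and $0\neq I\subset E$. Since $\dim I\geq2$, we have $v_1(B)>0$, and so $v_2(B)\geq\frac12\alpha^2\rk B$. From \eqref{eq:BG} and $v_1(K)\leq0$ we get
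\begin{equation}\label{eq:rank}
\alpha\rk B\leq v_1(B)\leq v_1(I).
\end{equation}

Suppose that $E=S_l$. Then $v_1(I)=d$, so $\rk B=0$ once $\alpha>d$. As $K$ is torsion-free, $K=0$. Also $\dim E/B\leq1$, because $D_l$ is integral.

Suppose that $E=M_y(m)$. By \eqref{eq:limit}, we may assume that $\alpha\geq1$ and $t-\alpha<1/(R^2H^3)$. If $\rk I<R$, then Lemma \ref{lem:kernel} gives $v_1(I)/\rk I\leq t-1/(R^2H^3)<\alpha$, contrary to \eqref{eq:rank}. So $\rk I=R$, and \eqref{eq:rank} reads
\[
\alpha\rk K+v_1(E/I)\leq R(t-\alpha)<1/H^3.
\]
Again $K=0$ and $\dim E/B\leq1$.

In both cases $B$ and $E$ have the same $v_0$ and $v_1$. So $\nu(B)\geq\nu(E)$ gives $v_2(E/B)\leq0$, and $E/B$ is zero-dimensional. This proves $(*)$.

By $(*)$, the first $\nu$-HN factor of $E$ has slope zero. Hence $E[1]\in\AC$, and $E[1]\in\PC(1)$ by Proposition \ref{prop:heart} and \eqref{eq:Im}. Let $0\to B'\to E[1]\to B''\to0$ be exact in $\PC(1)$, with $B'\neq0$. Then $\HC^0_\BC(B'')=0$, and there is an exact sequence
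\[
0\to\HC^{-1}_\BC(B')\to E\to\HC^{-1}_\BC(B'')\to\HC^0_\BC(B')\to0.
\]
The sheaf $E$ has depth at least two at all closed points, so no zero-dimensional sheaf maps nontrivially to $E[1]$. Thus $\HC^{-1}_\BC(B')\neq0$. By Proposition \ref{prop:heart} and $(*)$, $\HC^{-1}_\BC(B'')$ is a zero-dimensional sheaf. It lies in $\FC'_\alpha$, so it vanishes. Hence $B''=0$.

(2) By the definition of the two slicings, $E\mapsto E^w$ is an exact functor $\PC(1)\to\PC_0(1)$. It is fully faithful by \eqref{eq:kunneth}. If $E$ is simple, then $j_*E^w=j_{w*}E$ is stable by Lemma \ref{lem:simple}, so $E^w$ is simple.

For general $E$, a simple subobject of $E^w$ is therefore isomorphic to $B^w$ for a composition factor $B$ of $E$. By full faithfulness, its inclusion comes from an inclusion $B\subset E$. Passing to $E/B$ and using induction on the length proves the assertion.
\end{proof}

Fix $m$ satisfying Lemma \ref{lem:degree} and Proposition \ref{prop:wall}. Because $n_3$ is large, our first deformation will place $A_3$ above phase one. We therefore use a twist to turn $A_3$ from a subobject of $G$ into a quotient. Put
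\[
G'=T_{A_3}(G),\qquad P'_y=T_{A_3}(P_y).
\]

\begin{lem}\label{lem:subobjects}
The spherical object $G'$ lies in $\PC(1)$. It has an increasing filtration with successive quotients $A_1\oplus A_2$, $\OC_x$ and $A_3$. Every nonzero proper subobject of $G'$ is isomorphic to $A_1$, $A_2$ or $A_1\oplus A_2$, or has quotient $A_3$.
\end{lem}

\begin{proof}
By \eqref{eq:G}, $G\in\PC(1)$, and $G_3=G/(A_1\oplus A_2)$ is a nonsplit extension $0\to A_3\to G_3\to\OC_x\to0$. We have $\RHom(A_3,\OC_x)=\CB[-1]\oplus\CB[-2]$. The connecting map $\Ext^2(A_3,\OC_x)\to\Ext^3(A_3,A_3)$ is the Serre pairing with the extension class, so it is bijective. Thus $\RHom(A_3,G_3)=\CB\oplus\CB[-1]$, and the first summand is spanned by the inclusion. By the octahedral axiom,
\[
T_{A_3}(G_3)=\Cone(A_3\oplus A_3[-1]\to G_3)=\Cone(A_3[-1]\to\OC_x).
\]
As $T_{A_3}$ fixes $A_1$ and $A_2$, we obtain the filtration.

There are no nonsplit extensions among $A_1,A_2,A_3$, and $\OC_x$ occurs once in $G'$. So for a subobject $B\subset G'$, either $B$ or $G'/B$ is a direct sum of distinct $A_l$. Each $A_l$ occurs once and $G'$ is indecomposable, so no $A_l$ is both a subobject and a quotient of $G'$. Hence $A_3$ is not a subobject, and $A_1,A_2$ are not quotients.
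\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}\label{sub:proof}

We regard homomorphisms on $\Knum(X)$ as homomorphisms on $\Knum(Y)$ by composing with the pushforward to $X$.

\emph{Step 1: the first deformation.}
The classes $[\OC_x]$, $[\OC_{D_1}]$ and $[P'_y]$ are linearly independent, and the last does not depend on $y$. Choose $\vartheta\colon\Knum(X)\to\RB$ with
\[
\vartheta(\OC_x)=1,\qquad\vartheta(\OC_{D_1})=\frac{1+n_1+n_2+n_3}3,\qquad\vartheta(P'_y)=0.
\]
By \eqref{eq:class}, $\vartheta(A_l)=n_l-\vartheta(\OC_{D_1})$. Condition (3) of Setup \ref{setup} gives
\[
\vartheta(A_1)<0,\qquad\vartheta(A_2)<0,\qquad\vartheta(A_3)>0,\qquad\vartheta(G')=0.
\]
By Lemma \ref{lem:subobjects} and Proposition \ref{prop:wall}, each $(G')^w$ is $\vartheta$-stable in $\PC_0(1)$. By Lemmas \ref{lem:extension} and \ref{lem:degree}, so is each $(P'_y)^w$. The numerical classes of these objects are independent of $y$ and $w$. So Lemma \ref{lem:king} gives $\sigma_1\in\Sigma$ for which all $(G')^w$ and all $(P'_y)^w$ are stable of phase one.

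\emph{Step 2: the second deformation.}
The complex $\RHom(G',P'_y)=\RHom(G,P_y)$ is concentrated in degree one. The class $[G']$ is nonzero of rank zero, while $T_{G'}P'_y$ has nonzero rank. So there is $\vartheta'$ with $\vartheta'(G')=1$ and $\vartheta'(T_{G'}P'_y)=0$. Applying Lemmas \ref{lem:extension} and \ref{lem:king} at $\sigma_1$, we obtain $\sigma_2\in\Sigma$ for which all $(T_{G'}P'_y)^w$ are stable of phase one.

Since $\wt\Psi(\OC_{(y,w)})=P_y^w$, the two stability conditions
\[
\rho_1=\wt\Psi^{-1}\wt T_{A_3}^{-1}\sigma_1,\qquad
\rho_2=\wt\Psi^{-1}\wt T_{A_3}^{-1}\wt T_{G'}^{-1}\sigma_2
\]
are geometric.

\emph{Step 3: Galois conjugates.}
The $\Gamma_k$-conjugates of $\rho_l$ are geometric and have the same central charge as $\rho_l$. It remains to show that, for $l=1$ or $l=2$, they meet at least $N$ components.

Suppose first that $A_3$ has at least $N$ nonisomorphic conjugates. For $g\in\Gamma_k$ we have
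\[
g\rho_1\in\wt\Psi^{-1}\wt T_{gA_3}^{-1}\Sigma.
\]
As $A_3^{w_0}$ is $\sigma_0$-stable, Proposition \ref{prop:separate} shows that at least $N$ components arise.

Otherwise, the stabilizer $\Gamma'\subset\Gamma_k$ of the isomorphism class of $A_3$ has index less than $N$. The $\Gamma'$-orbit of $x$ then has more than $N$ elements. For $g\in\Gamma'$ we have $gG'=T_{A_3}(gG)$ and $\HC^0(gG)=\OC_{gx}$. So $G'$ has more than $N$ nonisomorphic $\Gamma'$-conjugates. Moreover
\[
g\rho_2\in\wt\Psi^{-1}\wt T_{A_3}^{-1}\wt T_{gG'}^{-1}\Sigma\qquad\text{for }g\in\Gamma'.
\]
As $(G')^{w_0}$ is $\sigma_1$-stable, Proposition \ref{prop:separate} again gives at least $N$ components. This proves (1).

In either case we have found conjugate spherical objects $E_1,\dots,E_N$ such that the components $\wt T_{E_1}\wt T_{E_i}^{-1}\Sigma$ are pairwise distinct. Each $\wt T_{E_1}\wt T_{E_i}^{-1}$ is the commutator of $\wt T_{E_1}$ with an element of $\Gamma_k$, so it acts trivially on $\Knum(Y)$. Hence every central charge of $\Sigma$ occurs in these $N$ components. As $N$ is arbitrary, (2) follows. \qed

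\section{Examples in any birational class}\label{sec:birational}

We use the following case of Horja's theorem on EZ-spherical objects \cite{Hor}. Let $\iota\colon\PB^1\times B\hookrightarrow Y$ be an embedding of smooth projective varieties with normal bundle $\OC_{\PB^1}(-1)^{\oplus2}\boxtimes\OC_B$, and let $q$ be the projection to $B$. Then
\[
\Theta=\Cone(\iota_*q^*q_*\iota^!\to\mathrm{id})
\]
is an autoequivalence of $D^b(Y)$. It sends $\OC_{\PB^1\times\{b\}}$ to $\OC_{\PB^1\times\{b\}}[-2]$, and it fixes every object whose support is disjoint from $\PB^1\times B$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Resolving a dominant rational map $V\dashrightarrow\PB^3$, we may assume that there is a surjective morphism $f\colon V\to\PB^3$. Choose $p\in\PB^3$ such that $f$ is smooth over a neighborhood of $p$. Put $F=f^{-1}(p)$, let $B$ be a connected component of $F$, and fix $b\in B$. Let $k$ be a finitely generated field over which these data, and generators of $\Knum(V)$ and $\Knum(F)$, are defined. Choose a nonsquare $t\in k$.

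Blow up $p$. In the exceptional plane, with coordinates defined over $k$, consider the line and the conic
\[
\ell=\{x_2=0\},\qquad c=\{x_0^2-tx_1^2=x_2^2\}.
\]
Both are isomorphic to $\PB^1$ over $k$. They meet transversally in two points $p_1,p_2$, which are conjugate over $k$. Blow up $\ell$ and then the strict transform $\wt c$ of $c$, and call the resulting threefold $T$.

The fiber over $p_i$ of the blow-up of $\ell$ has normal bundle $\OC\oplus\OC(-1)$, where $\OC$ is tangent to the exceptional divisor. The curve $\wt c$ meets this fiber once, transversally to that divisor. The normal bundle of the strict transform $R_i\subset T$ of the fiber is the subsheaf of sections pointing along $\wt c$ at the intersection point. It has degree $-2$ and no global sections, so it is $\OC(-1)^{\oplus2}$. The curves $R_1$ and $R_2$ are disjoint.

Put $Y=V\times_{\PB^3}T$. This smooth projective variety is obtained from $V$ by three blow-ups defined over $k$, with centers $F$, $\ell\times F$ and $c\times F$. By Orlov's formulas \cite{Orl}, $\Knum(Y)$ is generated by images of $\Knum(V)$ and $\Knum(F)$ under functors defined over $k$. So $k$ is large for $Y$.

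Since $Y\to T$ is smooth near $R_i$, the subvariety $R_i\times B\subset Y$ has the normal bundle required above. Let $\Theta_i$ be the associated autoequivalence, and put $E_i=\OC_{R_i\times\{b\}}$. Choose $g\in\Gamma_k$ with $g\sqrt t=-\sqrt t$. Then $gE_1=E_2$ and $g\Theta_1g^{-1}=\Theta_2$. Thus $\Phi=\Theta_1\Theta_2^{-1}$ acts trivially on $\Knum(Y)$, while
\[
\Phi(E_1)=E_1[-2],\qquad\Phi(E_2)=E_2[2].
\]
By Lemma \ref{lem:fixed}, the function $\sigma\mapsto\phi^+_\sigma(E_1)-\phi^+_\sigma(E_2)$ vanishes on $\Stab^\dagger(Y)$. It therefore equals $4s$ on $\Phi^s\Stab^\dagger(Y)$ for $s\in\ZZ$. These components are pairwise distinct, and they all have the same central charges.
\end{proof}

\begin{thebibliography}{LLL+26}

\bibitem[AH91]{AH} D.~Abramovich and J.~Harris, \emph{Abelian varieties and curves in $W_d(C)$}, Compositio Math. \textbf{78} (1991).

\bibitem[BMS16]{BMS} A.~Bayer, E.~Macr\`i, and P.~Stellari, \emph{The space of stability conditions on abelian threefolds, and on some Calabi--Yau threefolds}, Invent. Math. \textbf{206} (2016).

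\bibitem[BMT14]{BMT} A.~Bayer, E.~Macr\`i, and Y.~Toda, \emph{Bridgeland stability conditions on threefolds I: Bogomolov--Gieseker type inequalities}, J. Algebraic Geom. \textbf{23} (2014).

\bibitem[Bri07]{Bri} T.~Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. \textbf{166} (2007).

\bibitem[Che26]{Che} Y.~Cheng, \emph{A remark on the full support property}, arXiv:2608.14540.

\bibitem[CF26]{CF} Y.~Cheng and S.~Feyzbakhsh, \emph{Stability conditions on threefolds}, arXiv:2607.04788.

\bibitem[DM11]{DM} F.~Denef and G.~Moore, \emph{Split states, entropy enigmas, holes and halos}, J. High Energy Phys. (2011), no.~11, 129.

\bibitem[Fal94]{Fal} G.~Faltings, \emph{The general case of S.~Lang's conjecture}, Barsotti Symposium in Algebraic Geometry, Academic Press, 1994.

\bibitem[Fre94]{Fre} G.~Frey, \emph{Curves with infinitely many points of fixed degree}, Israel J. Math. \textbf{85} (1994).

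\bibitem[FLZ22]{FLZ} L.~Fu, C.~Li, and X.~Zhao, \emph{Stability manifolds of varieties with finite Albanese morphisms}, Trans. Amer. Math. Soc. \textbf{375} (2022).

\bibitem[Hor05]{Hor} R.~P.~Horja, \emph{Derived category automorphisms from mirror symmetry}, Duke Math. J. \textbf{127} (2005).

\bibitem[Kin94]{Kin} A.~King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. \textbf{45} (1994).

\bibitem[LN59]{LN} S.~Lang and A.~N\'eron, \emph{Rational points of abelian varieties over function fields}, Amer. J. Math. \textbf{81} (1959).

\bibitem[Li26]{Li} C.~Li, \emph{A remark on stability conditions on smooth projective varieties}, arXiv:2601.22994.

\bibitem[LLL+26]{LLL} C.~Li, Zh.~Liu, Zi.~Liu, E.~Macr\`i, A.~Perry, P.~Stellari, and X.~Zhao, \emph{Stability conditions and moduli spaces on projective families}, arXiv:2607.28411.

\bibitem[Mac07]{Mac} E.~Macr\`i, \emph{Stability conditions on curves}, Math. Res. Lett. \textbf{14} (2007).

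\bibitem[Nor26]{Nor} A.~Nordskova, \emph{Disconnected $\Stab(X)$ and infinitely many braid group orbits}, arXiv:2607.25391.

\bibitem[Orl92]{Orl} D.~Orlov, \emph{Projective bundles, monoidal transformations, and derived categories of coherent sheaves}, Izv. Ross. Akad. Nauk Ser. Mat. \textbf{56} (1992).

\bibitem[OY26]{OY} G.~Ouchi and T.~Yoshida, \emph{Disconnectedness of stability manifolds and their geometric loci, and separation of braid orbits of semiorthogonal decompositions}, arXiv:2610.41344.

\bibitem[Pol07]{Pol} A.~Polishchuk, \emph{Constant families of $t$-structures on derived categories of coherent sheaves}, Mosc. Math. J. \textbf{7} (2007).

\bibitem[Rek23a]{Rek1} N.~Rekuski, \emph{Contractibility of the geometric stability manifold of a surface}, arXiv:2310.10499.

\bibitem[Rek23b]{Rek2} N.~Rekuski, \emph{Stability of kernel sheaves associated to rank one torsion-free sheaves}, arXiv:2303.13459.

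\bibitem[ST01]{ST} P.~Seidel and R.~Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. \textbf{108} (2001).

\bibitem[Voi92]{Voi92} C.~Voisin, \emph{Densit\'e du lieu de Noether--Lefschetz pour les sections hyperplanes des vari\'et\'es de Calabi--Yau de dimension 3}, Internat. J. Math. \textbf{3} (1992).

\bibitem[Voi03]{VoiII} C.~Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.

\bibitem[Voi06]{Voi06} C.~Voisin, \emph{On integral Hodge classes on uniruled or Calabi--Yau threefolds}, Adv. Stud. Pure Math. \textbf{45} (2006); arXiv:math/0412279.

\end{thebibliography}
\end{document}
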